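\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\pal}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\pf}{\noindent{\it Proof.\ }}
\newcommand{\epf}{\hfill$\square$\par\medskip}

\begin{document}

\title{Gromov--Witten Invariants of Fano Complete Intersections in All Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the descendent Gromov--Witten invariants of Fano complete
intersections in projective space, in all genera and with arbitrary insertions,
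outside an explicit list of low degrees. For index $\rho$ the partition function
is a Givental transform of $\rho$ Witten--Kontsevich tau functions and a residual
factor. We prove that this factor obeys the dimension inequality of a variety
with nef canonical class, of an explicit dimension $\hat c$. When $\hat c>3$ it
has no terms of genus two or more. This covers all Fano hypersurfaces of degree at
least three except cubics of dimension $\le7$ and quartics of dimension $\le4$.
We also show that the Virasoro constraints alone do not in general determine the
invariants of a Fano complete intersection.
\end{abstract}

\section{Introduction}

Let $X\subset\PP^{n+r}$ be a smooth complete intersection of dimension $n\ge3$ and
degrees $d_1,\dots,d_r\ge2$, with hyperplane class $H$ and positive index
$\rho=n+r+1-\sum d_i$. Put $m=n-\rho$ and $c=\prod d_i^{d_i}$. Denote by
$a_1\le\dots\le a_{m+1}$ the numbers $j/d_i$, $0<j<d_i$. The genus zero theory of
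$X$ is governed by the series
\begin{equation}\label{I}
I=\sum_{k\ge0}q^{k+H/z}I_k,\qquad
I_k=\frac{\prod_i(d_iH)_{d_ik}}{(H)_k^{\,n+r+1}},\qquad
(x)_k=\frac{\prod_{i\le k}(x+iz)}{\prod_{i\le0}(x+iz)}.
\end{equation}
Namely, equip $\cH=H^*(X)\otimes\C[q^{\pm1}][[z]]$ with the pairing and the operator
\[
(\al,\beta)=\int_X\al(-z)\beta(z),\qquad
D=zq\pal_q+H*{}+\delta_{\rho,1}\,q\prod d_i!,
\]
where $*$ is the small quantum product. By the mirror theorem \cite{G1} the
two-point invariants give a fundamental solution $\iota$ with
$\iota\circ D=zq\pal_q\circ\iota$ and $\iota(1)=I$. Hence
\begin{equation}\label{ode}
D^{n+1}1=c\,q\,p(D)1,\qquad p(D)=\prod_j(D+a_jz).
\end{equation}
We use the grading $\deg z=1$, $\deg q=\rho$, $\deg H^j(X)=j/2$.

The operator $D$ annihilates the primitive classes. For $\rho>1$ this is a
dimension count; for $\rho=1$ see Lemma \ref{prim}. So $D$ mod $z$ has $\rho$
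simple eigenvalues $x_i$, the roots of $x^\rho=cq$, and the eigenvalue $0$. After
adjoining a root of $q$ there is a corresponding $D$-invariant decomposition
\begin{equation}\label{dec}
\cH=\cH^0\oplus\cH^1\oplus\dots\oplus\cH^\rho,\qquad
1=v+\sum_{i=1}^\rho\sigma_i(z)\phi_i .
\end{equation}
Here $\phi_i$ is the homogeneous generator of $\cH^i$, unique up to sign, with
$(\phi_i,\phi_i)=1$ and $D\phi_i=x_i\phi_i$. The {\it residual} summand $\cH^0$ has
a basis consisting of primitive classes $\gamma$ and of the vectors
\begin{equation}\label{b}
b_j=(D+a_1z)\cdots(D+a_jz)\,v,\qquad 0\le j\le m.
\end{equation}
All these series are computed recursively from (\ref{ode}).

For $s\ge1$ and $2g-2+s>0$ consider the ancestor invariants
\[
\la z^{l_1}\al_1,\dots,z^{l_s}\al_s\ra_g=\sum_kq^k
\int_{[\overline M_{g,s}(X,k)]^{\rm vir}}\prod_i{\rm ev}_i^*\al_i\,(-\bar\psi_i)^{l_i},
\]
where $\bar\psi_i$ is pulled back from $\overline M_{g,s}$. Together with $\iota$
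they give all descendent invariants by the Kontsevich--Manin formula \cite{G2}.

\medskip
\noindent{\bf Definition.} A {\it frame} is a submodule $V\subset\cH$ over the
coefficient ring such that $\cH=V[[z]]$ and the pairing on $V$ does not depend on
$z$. A basis with Gram matrix $G(z)$ spans a frame after multiplication by
$(G(0)^{-1}G(z))^{-1/2}$. We call this the frame of the basis.
\medskip

The ancestor invariants are the correlators in the frame $H^*(X)$. Givental's
$R$-matrix action defines correlators in any other frame by the finite sum over
stable graphs
\begin{equation}\label{graph}
\la\al_1,\dots,\al_s\ra_g^{V'}=\sum_\Gamma\frac1{|{\rm Aut}\,\Gamma|}
\Big(\bigotimes_{\rm vertices}\la\cdots\ra^V\Big)
\Big(\bigotimes_i\al_i\otimes\bigotimes_{\rm edges}\frac{C_{V'}-C_V}{z_1+z_2}\Big),
\end{equation}
where $C_V\in V\otimes V$ is the bivector dual to the pairing. Let $V^0$ be the
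frame of the basis $b_j,\gamma$, and let $V$ be spanned by $V^0$ and the $\phi_i$.
The correlators in the frame $V$ with all insertions in $\cH^0$ will be called
residual. Finally, put
\begin{equation}\label{wt}
\begin{gathered}
w=\begin{cases}1+\rho/d_1,&r=1,\\ 1,&r\ge2,\end{cases}\qquad \hat c=wm,\\
\wt(z^lb_j)=l+wj,\qquad \wt(z^l\gamma)=l+\hat c/2 .
\end{gathered}
\end{equation}
For a hypersurface of degree $d$ one has $\hat c=(n+2)(1-2/d)$.

\medskip
\noindent{\bf Main Theorem.} {\em 1. In the frame $V$ the correlators with
insertions from different summands of (\ref{dec}) vanish, and
\begin{equation}\label{WK}
\la z^{l_1}\phi_i,\dots,z^{l_s}\phi_i\ra^V_g=\sigma_i(0)^{2-2g-s}
\int_{\overline M_{g,s}}e^{\sum\theta_j\kappa_j}\prod_k(-\psi_k)^{l_k},
\end{equation}
where $\sigma_i(-z)=\sigma_i(0)\exp(-\sum_{j\ge1}\theta_jz^j)$.

\noindent 2. A residual correlator $\la\al_1,\dots,\al_s\ra_g^V$ with insertions of the
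form $z^lb_j$, $z^l\gamma$ vanishes unless
\begin{equation}\label{bound}
\sum_i(\wt\al_i-1)\le(3-\hat c)(g-1).
\end{equation}

\noindent 3. If $\hat c>3$, all residual correlators of genus $g\ge2$ vanish.}
\medskip

The essential assertion is Part 2. The residual correlators of genus zero and one
are evaluated in Theorem \ref{low}. Applying (\ref{graph}) with $V'=H^*(X)$ we obtain

\begin{cor}\label{cor1}
If $\hat c>3$, every Gromov--Witten invariant of $X$, with arbitrary descendents
and primitive insertions, is given by a finite graph sum. Its ingredients are the
equation (\ref{ode}), the classical cohomology of $X$ with its Hodge numbers, and
the Witten--Kontsevich intersection numbers. The condition $\hat c>3$ fails only
for quadrics, cubics with $n\le7$, quartics with $n\le4$, and the multidegrees
\[
(2,2),\ (2,3),\ (2,2,2),\ (2,4),\ (3,3),\ (2,2,3),\ (2,2,2,2).
\]
\end{cor}

For the last four multidegrees, the cubic sevenfold and the quartic fourfold we
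have $\hat c=3$, and one number in each genus $g\ge2$ remains to be supplied. For
$\hat c<3$ Parts 1 and 2 still hold, but we do not compute the residual correlators.

Eguchi, Hori and Xiong \cite{EHX} proposed to obtain higher genus invariants from
genus zero by solving the Virasoro constraints. For semisimple quantum cohomology
this programme was carried out by Dubrovin and Zhang \cite{DZ1}, and the answer is
expressed by the formula of Givental and Teleman \cite{G2,T}. Dubrovin and Zhang
identified the answer for $\PP^1$ with a tau function of the extended Toda
hierarchy in \cite{DZ2}, where they also point out that the programme cannot work
for Calabi--Yau manifolds. Fano complete intersections are the natural next test,
since their quantum cohomology is, with few exceptions, nowhere semisimple. A proof
of the Virasoro constraints for them has recently been given in \cite{O}; we do not
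use it. These constraints turn out to be insufficient.

\begin{cor}\label{cor2}
Let $m\ge3$ and $g\ge2$, and let $\rho$ divide $(n-3)(g-1)$. The Virasoro, dilaton
and dimension constraints form a linear system for the genus $g$ descendent
potential of $X$, the lower genera being given. The associated homogeneous system
has a nonzero solution which is a power series in $q$ and the times and satisfies
the $(3g-2)$-ansatz.
\end{cor}

For $\hat c>3$ this solution is excluded by (\ref{bound}), which is a growth
condition at $q=\infty$. We prove (\ref{bound}) by adding one equation at a time,
using the deformation to the normal cone as in the work of Fan and Lee \cite{FL}.
Related results are discussed at the end of Section 5.

\section{Some properties of frames and of the residual summand}

We use the quantization formalism of \cite{G2,G3,CG}, with the sign of $z$
reversed. Odd classes are treated by the Koszul rule. All our frames are
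homogeneous, so a residual correlator with homogeneous insertions is a multiple of
$q^k$, where $k$ is an integer and
\begin{equation}\label{dim}
\rho k=(n-3)(g-1)+\sum_i(\deg\al_i-1).
\end{equation}

We begin with the standard formal splitting lemma.

\begin{lemma}\label{split}
Let $\pal$ be a derivation of a $\C$-algebra $A$, and let $D=z\pal+\dots$ be a
connection on a projective $A[[z]]$-module of finite rank. A $D$-invariant
decomposition mod $z$, with pairwise comaximal characteristic polynomials of $D$,
lifts uniquely to a $D$-invariant decomposition of the module. No nonzero linear
map between different summands commutes with $D$, even after $z$ is inverted.
\end{lemma}

\pf The commutator with $D$ mod $z$ is invertible on off-diagonal blocks. So these
blocks can be removed order by order in $z$, and the leading coefficient of an
off-diagonal map commuting with $D$ must vanish.\epf

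It follows that such decompositions are orthogonal, homogeneous, and invariant
under connections commuting with $D$. This gives (\ref{dec}). If $\phi$ is a
homogeneous generator of $\cH^i$ with $(\phi,\phi)=1$, then $D\phi=(x_i+z\beta)\phi$
with $\beta$ an odd series in $zq^{-1/\rho}$. One integration in $q$ removes $\beta$
and produces $\phi_i$.

A system of correlators related by (\ref{graph}) will be called a {\it theory}.
Each theory below has a vacuum vector $v$; for the ancestor invariants it is $1$.
The string and dilaton equations hold in every frame:
\begin{equation}\label{string}
\begin{aligned}
\la v,\al_1,\dots,\al_s\ra_g&=-\sum_i\la\al_1,\dots,[\al_i/z]_+,\dots,\al_s\ra_g,\\
\la zv,\al_1,\dots,\al_s\ra_g&=(2-2g-s)\la\al_1,\dots,\al_s\ra_g .
\end{aligned}
\end{equation}
The exceptional cases are $\la v,\al,\beta\ra_0=(\al,\beta)|_{z=0}$ and
$\la zv\ra_1=-\chi/24$, where $\chi$ is the superrank of the module.

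The partition function
$Z^V=\exp\sum\epsilon^{2g-2}\la t,\dots,t\ra^V_g/s!$ is regarded, up to a constant
factor, as a function of $zv+t$. Its genus zero part defines a Lagrangian cone in
$\cH((z))$ which does not depend on $V$. We need two operations on theories.

{\it Rescaling} by $\omega$ multiplies the pairing by $\omega^{-1}$ and the genus $g$
correlators by $\omega^{g-1}$.

{\it Transport.} Let $zv'$ be a point of the cone depending on formal parameters
$\eta$, with $v'\equiv v$ mod $\eta$. The tangent space $T$ at this point is a
$z$-module with a perfect pairing, $T\equiv\cH$ mod $\eta$, and
$\pal_\eta T\subset z^{-1}T$. Choose a frame $V'$ of $T$ and an isometry $V\to V'$
congruent to the identity. Its quantization takes $Z^V$ to a function whose
expansion at $zv'$ defines a theory on $T$ with vacuum $v'$. In each order in $\eta$
this quantization is a differential operator whose coefficients are polynomials in
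the entries of the isometry. So transport preserves a subring of coefficients if
$v'$ and $V'$ are defined over it. It preserves a direct sum if $V'$ splits
accordingly.

We say that a theory {\it splits along} $\phi$ if $(\phi,\phi)=1$ and the following
holds in frames containing $\phi$: the correlators mixing $\phi$ with its
orthogonal complement vanish, and those of $\phi$ are given by (\ref{WK}) with
$\sigma=(\phi,v)$. This means that the Witten--Kontsevich tau function is a factor
of $Z^V$. By the string equation, the property survives transport if $\phi$ is
replaced by $e^{u/z}\phi\in T$, with $u$ a scalar.

\begin{lemma}\label{unique}
If a theory splits along $\phi$ and along $f(z)\phi$, then $f=\pm1$.
\end{lemma}

\pf We have $f=\pm\exp\sum f_kz^{2k-1}$. By Mumford's formula the change of frame
multiplies the integrand of (\ref{WK}) by $\exp\sum c_kf_k\,{\rm ch}_{2k-1}$, where
$c_k\ne0$ and ${\rm ch}$ is the Chern character of the Hodge bundle. Let $f_g$ be
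the first nonzero coefficient. In genus $g$ the class ${\rm ch}_{2g-1}$ is a nonzero
multiple of $\lambda_g\lambda_{g-1}$, and
$\int_{\overline M_{g,1}}\lambda_g\lambda_{g-1}\psi^{g-1}\ne0$ \cite{FP}. So (\ref{WK})
cannot hold in both frames.\epf

\begin{lemma}\label{lattice}
The $\C[q^{-1}][[z]]$-span $L$ of $b_0,\dots,b_m$ is $D$-invariant, and $p(D)=0$ on
$L/q^{-1}L$. The pairing $q(\cdot,\cdot)$ on $L$ takes values in $\C[q^{-1}][[z]]$.
Modulo $q^{-1}$, the entry $q(b_i,b_j)$ is a nonzero constant for $i+j=m$ and is
zero otherwise. This pairing is perfect.
\end{lemma}

\pf Divide a homogeneous polynomial in $D,z$ by $p(D)$, apply it to $v$, and
substitute $p(D)v=(cq)^{-1}D^{n+1}v$. The quotient acquires a factor $q^{-1}$, and
the degree in $D,z$ goes up by $\rho$. Iteration converges since $D$ is nilpotent
mod $z$ on $\cH^0$. This proves the first assertion.

By homogeneity the Gram matrix contains a highest power $q^k$. Its coefficient is a
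nonzero form on $L/q^{-1}L$ satisfying
$(\al,D\beta)-(D\al,\beta)=kz(\al,\beta)$. The eigenvalues of $D$ are $-a_jz$, so
$k=-a_i-a_j$ for some $i,j$. Since $k$ is an integer, $k=-1$.

For this form the adjoint of $D+a_iz$ is $D+(1-a_i)z=D+a_{m+2-i}z$. So it vanishes on
$(b_i,b_j)$ for $i+j>m$, because $p(D)=0$. It vanishes for $i+j<m$ by degree.
Finally, the full Gram matrix mod $z$ is nondegenerate and vanishes for $i+j>m$.
Its antidiagonal entries have degree $-\rho$, so they are nonzero multiples of
$q^{-1}$.\epf

\section{Deformation to the normal cone}

Let $Y$ be cut out by the first $r-1$ equations of $X$, and let $f$ be the last
equation, of degree $d=d_r$. By deformation invariance we may assume that $Y$ is
smooth. Its data are denoted by $\rho'=\rho+d$, $m'=m+1-d$, $c'$, $p'$, $I'_k$. The
blow-up of $Y\times\PP^1$ along $X\times\{\zeta_1=0\}$ is
\[
M=\{f\xi_0\zeta_0=\xi_1\zeta_1\}\subset\PP_Y(\mathcal O\oplus\mathcal O(d))\times\PP^1 .
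\]
The group $\C^*$ acts through $\PP^1$, with equivariant parameter $\lambda$. The
divisors of $\xi_0,\xi_1,\zeta_0,\zeta_1$ have classes $e$, $e+dH-\lambda$,
$h-\lambda$, $h$. We use only curves of degree zero over $\PP^1$. A curve with
degrees $k$ and $j$ against $H$ and $e+dH$ is weighted by $Q^ky^j$. Then
$\deg Q=\rho$ and $\deg y=\deg\lambda=1$. Since $M$ is projective, {\it its
equivariant ancestor invariants are polynomials in $Q,y,\lambda$.}

There are three fixed components $F$. The table lists their data and defines
$\omega_F$, $q_F$, $u_F$.
\[
\begin{array}{c|c|c|c|c|c|c}
F&h&e&\mbox{normal bundle}&\omega_F&q_F&u_F\\ \hline
X&\lambda&0&\lambda,\ dH-\lambda&-\lambda^2&Q(-y/\lambda)^d&0\\
Y_0&\lambda&\lambda-dH&\lambda-dH&\lambda&Q\lambda^d&y+\lambda\log y\\
Y_\infty&0&0&-\lambda&-\lambda&Qy^d&y
\end{array}
\]

The variety $M$ is a Fano complete intersection of nef divisors in a toric
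manifold. Its equivariant $I$-function is
\begin{equation}\label{IM}
I_M=\sum_{k,j\ge0}Q^{k+H/z}y^{j+(e+dH)/z}I_{k,j},\qquad
I_{k,j}=\frac{I'_k\,(e+dH+h-\lambda)_j}{(e+dH-\lambda)_j\,(e)_{j-dk}}.
\end{equation}
Apart from the divisor factor it equals $1+y/z+O(z^{-2})$. The mirror theorem
\cite{G1,C} therefore says that $e^{-y/z}I_M$ is the small $J$-function. Let
$\iota_M$ be the fundamental solution with $\iota_M(1)=I_M$. It corresponds to the
commuting operators
\[
D=zQ\pal_Q+H*,\qquad B=zy\pal_y+(e+dH)*{}+y,\qquad E=B-dD .
\]
These commute with multiplication by $h$, and $h(h-\lambda)=0$. The ambient
cohomology is the submodule generated from $1$ by $D,E,h$. Its orthogonal
complement $P$ is spanned by the classes $\gamma$, $(h-\lambda)\gamma$ with $\gamma$
primitive on $Y$, and by the push-forwards $\tilde\gamma$ from the exceptional
divisor of the primitive classes $\gamma$ of $X$. The class $\tilde\gamma$ restricts
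to $\lambda\gamma$ on $X$ and to zero on $Y_0$ and $Y_\infty$.

\begin{lemma}\label{rel}
The following operators annihilate $1$:
\begin{align}
&(h-\lambda)(E-y),\qquad (B-\lambda)E-y(B+h-\lambda+z),\label{r12}\\
&(h-\lambda)\big(D^{n+2}-c'Qy^dp'(D)\big),\label{r3}\\
&D^{n+1}(B-h-y)-d\,c'Qy\,p'(D)\prod_{i=0}^{d-2}(E-iz).\label{r4}
\end{align}
\end{lemma}

\pf We apply the operators to $I_M$. The class $h-\lambda$ is supported on
$Y_\infty$, where $I_M=e^{y/z}I'(Qy^d)$. This gives the first and third relations.
The second expresses the ratio $I_{k,j}/I_{k,j-1}$.

Using that ratio and $(B-h)(B+h-\lambda)=B(B-\lambda)$, we find that the $(k,j)$
coefficient of $D^{n+1}(B-h-y)I_M$ is $dD^{n+2}E^{-1}I_{k,j-1}$, with $D=H+kz$ and
$E=e+(j-dk)z$. Substituting the ratio $I_{k,j-1}/I_{k-1,j-1}$, which contains the
factor $E$, gives (\ref{r4}). The boundary terms with $j=0$ or $k=0$ vanish because
on $M$
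\[
e(e+dH-\lambda)=e(e+dH-h)=H^{n+1}(e+dH-h)=H^{n+2}=0 .
\]
\epf

For a normal line bundle with Chern class $\omega+x$, where $\omega=\pm\lambda$, put
\[
g_\omega(x)=\exp\sum_{j\ge1}\frac{(-1)^{j-1}z^j\,{\sf B}_{j+1}(1+x/z)}{j(j+1)\,\omega^j}.
\]
Here ${\sf B}_j$ are the Bernoulli polynomials, so that
$(\omega+x)_k=\omega^kg_\omega(x+kz)/g_\omega(x)$. Let
$\Delta_F=\prod\omega^{x/z}g_\omega(x)$, the product being over the normal bundle of
$F$. Let $\iota_F$ be the fundamental solution of $F$ at $q=q_F$. Define
\[
U_F(\al)=e^{-u_F/z}\,\iota_F^{-1}\Delta_F^{-1}\big(\iota_M(\al)|_F\big),
\]
with all coefficients expanded at $z=0$. Up to the scalar $du_F$, this map
intertwines the connection of $M$ with the pull-back of the connection of $F$.
Restricting (\ref{IM}) to $F$ gives $U_F(1)=\Phi_F(D)1$, where
\begin{equation}\label{Phi}
\begin{gathered}
\Phi_X=\frac1{g_\lambda(0)g_{-\lambda}(dD)}\sum_{j\ge0}\frac{y^j}{j!z^j}\frac{(dD)_j}{(dD-\lambda)_j},\\
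\Phi_{Y_0}=\frac1{g_\lambda(-dD)}\sum_{j\ge0}\frac{(-y)^j}{j!z^j}\frac{(-dD-z)_j}{(\lambda-dD)_j},
\qquad\Phi_{Y_\infty}=\frac1{g_{-\lambda}(0)} .
\end{gathered}
\end{equation}
For $Y_0$ we used Kummer's identity ${}_1F_1(a;b;x)=e^x{}_1F_1(b-a;b;-x)$. With
$\eta=(1/\lambda,y/\lambda)$ we have $\Phi_F\in\C[D,z^{\pm1}][[\eta]]$ and
$\Phi_F\equiv1$ mod $\eta$.

Put $\cB_F=\C[q_F^{\pm1}][[\eta]]$. Its homogeneous elements are Laurent series in
$Q,y$. So all our formulae can be compared in an algebraic closure $\mathbb K$ of the
fraction field of $\C[\lambda^{\pm1}][[Q,y]]$.

\begin{lemma}\label{loc}
Transport the theory of $F$ to the vacuum $\Phi_F(D)1$ and rescale it by $\omega_F$.
Denote its module by $T_F$. The map $\bigoplus U_F$ identifies the theory of $M$
over $\mathbb K$ with the direct sum of these three theories.
\end{lemma}

This is Givental's form of the localization formula. It is proved in the Appendix.

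\begin{lemma}\label{prim}
The operator $D$ annihilates $P$ and the primitive classes of $X$. On $P$ the map
$U_F$ is restriction to $F$ followed by multiplication by
$\prod g_\omega(0)^{-1}$.
\end{lemma}

\pf Consider a genus zero two-point invariant of basis elements of $P$, with
$k\ge1$. If one element is supported on $Y_\infty$, the invariant comes from $Y$ and
vanishes since $\rho'>1$. Otherwise the total degree is at most $n+2$, while the
virtual dimension is $n+1+\rho k+j$. This leaves two classes $\tilde\gamma$ and $j=0$.
Such curves lie in $Y_0$, where $\tilde\gamma$ vanishes. So $H*P=0$.

The subspaces of $P$ supported on $X,Y_0,Y_\infty$ are separated by parity and by
$h$. By (\ref{r12}) mod $z$ and the classical limit, $E$ acts on them by the scalars
$0$, $\lambda+y$, $y$. Hence $\iota_M(\al)|_F=e^{u_F/z}\al|_F$ for $\al\in P$.

It remains to check that $\iota_X(\gamma)=\gamma$ when $\rho=1$. We have just seen
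that $\iota_X^{-1}(\gamma)\in T_X$. Reduction mod $\eta$ shows that
$\iota_X^{-1}(\gamma)=\gamma+O(1/z)$ contains no negative powers of $z$.\epf

By Lemma \ref{split}, applied order by order in $\eta$, the module $T_F$ splits along
the decomposition (\ref{dec}) for $F$. Since $\pal_\eta T_F\subset z^{-1}T_F$, its
summands of rank one have generators
\begin{equation}\label{phiF}
\phi_{F,i}=\omega_F^{1/2}e^{u_{F,i}/z}\phi_i,\qquad u_{F,i}\equiv0\bmod\eta .
\end{equation}
They are homogeneous and have norm one. They are also {\it flat}, by which we mean
that $D$ and $B$ multiply them by scalars independent of $z$. The remaining summand
is denoted by $T_F^0$.

\begin{lemma}\label{spec}
The summands generated by the $\phi_{X,i}$ and $\phi_{Y_0,i}$ form a single Galois
orbit over $\C(Q,y,\lambda)$. The sum $\cH_M^0=\bigoplus T^0_F$ is the summand on which
$D$ mod $z$ is nilpotent. This summand and its complement are defined over
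$A=\C[Q^{\pm1},y^{\pm1},\lambda]$.
\end{lemma}

\pf In this proof and the next, $H,e$ denote $D,E$ mod $z$. Consider a joint
eigenvalue of $H,e,h$ with $H\ne0$. If $h=0$, then $e=y$ and $H^{\rho'}=c'Qy^d$. If
$h=\lambda$, Lemma \ref{rel} gives
\begin{equation}\label{curve}
dyH=e(e+dH-\lambda-y),\qquad H^{\rho'}=c'Qe^d .
\end{equation}
Eliminating $H$ we obtain
\begin{equation}\label{irr}
e^\rho(e-\lambda-y)^{\rho'}=c'd^{\rho'}Q\,(y-e)^{\rho'} .
\end{equation}
This equation is linear in $Q$ with coprime coefficients, so it is irreducible.

The generators $\phi_{X,i}$, $\phi_{Y_0,i}$ give $\rho+\rho'$ distinct joint
eigenvalues with $H\ne0$ and $h=\lambda$, so they exhaust its roots. None of these
occurs on a summand $T_F^0$: different $F$ are separated by the classical values of
$e,h$, and different summands of $T_F$ by the value of $H$ mod $\eta$. The same
reasoning applies to $h=0$. This proves the first two assertions.

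The product of the roots of (\ref{irr}) is a monomial in $Q,y$. By (\ref{curve}) so
is the product of all nonzero eigenvalues of $H$. It is a unit of $A$, and Lemma
\ref{split} applies over $A$.\epf

Next we extend $\cH^0_M$ to $Q=\infty$. Put
\[
\cR=\C[Q^{-1},y^{\pm1},\lambda],\qquad \cR'=\cR[\lambda^{-1},(\lambda+y)^{-1}].
\]
Let $v_M$ be the component of $1$ in $\cH^0_M$, and let $v_F$ be its component in
$T_F^0$. Write $m_F$ for $m$ or $m'$ as appropriate.

\begin{lemma}\label{latM}
The vectors
\begin{equation}\label{basis}
D^iv_M,\ hD^iv_M,\ ED^iv_M\ \ (0\le i\le m'),\qquad E^jD^{m'+1}v_M\ \ (0\le j\le d-2)
\end{equation}
form a basis of the ambient part of $\cH_M^0$ over $A[[z]]$. Their $\cR[[z]]$-span
$\cL$ is invariant under $D,E,h$, and $Q(\cdot,\cdot)$ is a perfect pairing on it.
Over $\cR'$ it has the basis $D^iv_F$, $0\le i\le m_F$.
\end{lemma}

\pf Take the cyclic module over the operator ring generated by $\cR,z,D,E,h$ with
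the relations of Lemma \ref{rel}, the last two divided by $Q$. Its $(D,z)$-adic
completion maps to $\cH^0_M$. Modulo $z$ the completion is a commutative ring $S$,
and by (\ref{r12}) it is spanned over $\cR[[H]]$ by $1,h,e$. Relation (\ref{r3}) is a
unit multiple of $(h-\lambda)H^{m'+1}$.

For $h=\lambda$ the first equation (\ref{curve}) holds in $S$, so $e$ divides $H$. As
$n+1=(m'+1)+(d-1)+\rho$ and $\rho\ge1$, relation (\ref{r4}) then becomes a unit
multiple of $H^{m'+1}e^{d-1}$. Thus $H^{m'+1}S$ is a cyclic module over
$S/(h-\lambda,e^{d-1})$. In that ring $y-e$ is invertible, and $H$ is a polynomial in
$e$. So the monomials (\ref{basis}) span $S$ over $\cR$, and hence they span the
completed module over $\cR[[z]]$. Their number is $(m+1)+2(m'+1)$, the rank of the
ambient part of $\cH^0_M$. This proves that they form a basis and that $\cL$ is
invariant.

The eigenvalues $0,\lambda+y,y$ of $e$ have invertible differences in $\cR'$. So
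$\cL$ splits over $\cR'$ into three summands. On each of them $e$ is a polynomial
in $H$, by (\ref{r12}) and Hensel's lemma. Therefore the $D^iv_F$ form a basis.

The map $U_F$ takes $D^iv_F$ to $D^i\Phi_F(D)v$, where $v$ is the residual vacuum of
$F$. By Lemma \ref{lattice} the pairings of these vectors have degree at most $-1$
in $Q$, and their Gram determinant mod $z$ has degree exactly $-(m_F+1)$. Hence
$Q(\cdot,\cdot)$ takes values in $\cR[[z]]$ on $\cL$, and its determinant mod $z$
has degree zero in $Q$. This determinant is a unit of $A$, so it is a unit of
$\cR$.\epf

\section{Proof of the main theorem}

By induction on $r$ we prove Part 1 together with the following statement.

\medskip
\noindent$(*)$ {\em A residual correlator of genus $g$, with insertions $z^lb_j$ and
with $\nu$ insertions $z^l\gamma$, has degree at most $g-1+\nu/2$ in $q$.}
\medskip

\noindent By (\ref{dim}) this is the inequality (\ref{bound}) with $w=1$, $\hat c=m$.
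For $r=0$ there is no residual summand, and Part 1 is Givental's formula for
projective space \cite{G2,T}. Assume both statements for $Y$.

\medskip
{\bf Step 1.} {\it Proof of Part 1.} By the induction hypothesis and Lemma \ref{loc},
the theory of $M$ splits along each $\phi_{Y_0,i}$ and $\phi_{Y_\infty,i}$. This
theory is defined over $K=\C(Q,y,\lambda)$. By Lemma \ref{unique}, an automorphism
of $\mathbb K$ over $\overline K$ can only change the sign of $\phi_{Y_0,i}$. So the
coefficients of $\phi_{Y_0,i}$ are algebraic over $K$.

Galois conjugation preserves splitting, flatness and homogeneity. By Lemma
\ref{spec}, for each $i$ the theory of $M$ therefore splits along a flat homogeneous
vector $f_i(z)\phi_{X,i}$. Flatness of both vectors shows that $f_i$ does not depend
on $Q,y$. By homogeneity $f_i\in\pm1+(z/\lambda)\C[[z/\lambda]]$. Thus the splitting
of the theory on $T_X$ can be reduced mod $\eta$, after the rescaling is undone. The
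reduction says that the theory of $X$ splits along every $\phi_i$, which is Part 1.

\medskip
{\bf Step 2.} {\it Proof of $(*)$.} By Step 1 the theory of $M$ has a direct summand
on $\cH^0_M$, and this is the sum of the theories on the $T_F^0$. Let $V_M$ be the
frame of the basis consisting of (\ref{basis}) and a basis of $P$. By Lemmas
\ref{spec} and \ref{latM} it extends to a frame of the whole module over $A$. Hence
by (\ref{graph})
\begin{equation}\label{poly}
\la\al_1,\dots,\al_s\ra_g^{V_M}\in\C[Q^{\pm1},y^{\pm1},\lambda]
\qquad\mbox{for }\al_i\in\cL\oplus P[[z]].
\end{equation}

Let $V_F$ be the frame of $T^0_F$ obtained from $v_F$ by the rule (\ref{b}) for $F$,
together with the classes in $P$ supported on $F$. By Lemma \ref{prim} it reduces
mod $\eta$ to the residual frame of $F$. The correlators in these frames are Laurent
polynomials in $Q$. Call such a correlator {\it bounded} if its degree in $Q$ is at
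most $g-1+\nu/2$, for ambient insertions in the $\cR'[[z]]$-span of $\cL$ and $\nu$
insertions in $P[[z]]$.

For $F=Y_0,Y_\infty$ all correlators are bounded. Indeed, rescale the residual
theory of $Y$ by $q^{-1}$ and multiply the primitive classes by $q^{-1/2}$. By $(*)$
for $Y$, it is then defined over $\C[q^{-1/2}]$. By Lemmas \ref{lattice} and
\ref{prim}, the vacuum $\Phi_F(D)v$ and the frame $V_F$ are defined over
$\C[q^{-1/2}][[\eta]]$. Transport preserves this subring.

For $F=X$ we use induction on $3g-3+s$. Take insertions $\al_i$ of the form
\[
z^l(D+a_1z)\cdots(D+a_jz)v_M\quad(0\le j\le m),\qquad z^l\tilde\gamma .
\]
Their components in $T_X^0$ generate all the insertions that have to be considered.
Express (\ref{poly}) by (\ref{graph}) in terms of the frame $\bigoplus V_F$. The two
frames have the same primitive part, and their ambient parts are frames of $\cL$
over $\cR'$. By Lemma \ref{latM} the edge bivector is therefore ambient and of
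degree at most $1$ in $Q$.

In a graph with an edge every vertex has a smaller value of $3g-3+s$, so it is
bounded. The graph then has degree in $Q$ at most
\[
\sum_{\rm vertices}(g_x-1+\nu_x/2)+\#\{\rm edges\}=g-1+\nu/2,
\]
where $g_x,\nu_x$ refer to the vertex $x$. The one-vertex terms of $Y_0$ and
$Y_\infty$ are also bounded. Consequently, for $k>g-1+\nu/2$, the coefficient of $Q^k$
in $\la\al_1,\dots,\al_s\ra_g^{V_X}$ equals that in (\ref{poly}). In particular {\it it
is a polynomial in $\lambda$.}

On the other hand, Lemmas \ref{loc} and \ref{prim} give
\begin{equation}\label{order}
\la\al_1,\dots,\al_s\ra_g^{V_X}\in\lambda^{2g-2+\nu}\,\cB_X,\qquad q_X=Q(-y/\lambda)^d .
\end{equation}
So the same coefficient is $O(\lambda^{2g-2+\nu-dk})$ as $\lambda\to\infty$. The integer
$k$ exceeds $g-1+\nu/2\ge-1$, so $k\ge0$ and $dk\ge2k>2g-2+\nu$. The coefficient
therefore vanishes. This completes the induction on $3g-3+s$. Dividing
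(\ref{order}) by $\lambda^{2g-2+\nu}$ and reducing mod $\eta$ gives $(*)$ for $X$.
Part 2 is proved for $r\ge2$.

\medskip
{\bf Step 3.} {\it Hypersurfaces.} For $r=1$ we have $\cH^0_M=T^0_X$. By Lemma
\ref{latM} the vectors
\[
\beta_j=y^{-j}E(E-z)\cdots(E-(j-1)z)\,v_M,\qquad0\le j\le d-2,
\]
and the classes $\tilde\gamma$ form a basis over $A[[z]]$. So their correlators, in
the frame of this basis, lie in $A$. The derivation underlying $E$ kills $q_X$, and
(\ref{Phi}) gives
\[
U_X(\beta_j)=\big((z\pal_y)^j\Phi_X\big)(D)\,v=(-d/\lambda)^j\big(b_j+O(\eta)\big).
\]
Hence this frame reduces to $V^0$ mod $\eta$.

Suppose that a residual correlator of $X$, with insertions $z^{l_i}b_{j_i}$ and $\nu$
primitive insertions, is a nonzero multiple of $q^k$. Then the corresponding
correlator of $M$ contains the monomial
$Q^ky^{dk}\lambda^{2g-2+\nu-\sum j_i-dk}$. It lies in $A$, so
\[
dk\le2g-2+\nu-\sum j_i .
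\]
Multiply by $\rho/d$ and substitute (\ref{dim}). Since $n-2\rho/d=\hat c$, the result
is (\ref{bound}).

\medskip
{\bf Step 4.} {\it Proof of Part 3.} Let $\hat c>3$ and $g\ge2$. Every basis vector
other than $v$ has weight at least $1$. So by (\ref{bound}) a residual correlator
with no insertion $v$ vanishes. The string equation (\ref{string}) and induction on
the number of insertions give the vanishing of the others.\epf

\section{The residual potential and the Virasoro constraints}

The superrank of $\cH^0$ is $\chi_0=\chi(X)-\rho$. Put
\[
\mu_j=j-\frac n2+\rho a_{j+1},\qquad
\Sigma=\sum_{j=0}^m\mu_j^2+(-1)^n\sum_i\Big(i-\frac n2\Big)^2h^{i,n-i}_{\rm prim}(X).
\]

\begin{theorem}\label{low}
Let $\hat c\ge3$. The residual correlators are determined by (\ref{string}), Part 3
of the Main Theorem and the following statements.

1. The ambient part of the residual cone is swept out by the vectors
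$z\,e^{R(D,z)/z}v$, where $R$ runs over polynomials with formal coefficients. A genus
zero correlator with a primitive insertion and no insertion $v$ vanishes.

2. A correlator of genus $g\ge1$ with no insertions $v$, $zv$ vanishes unless $w=1$
and all its insertions equal $b_1$.

3. If $m\ge3$, then for $s$ insertions
\begin{equation}\label{g1}
\la b_1,\dots,b_1\ra_1=(s-1)!\,(a_2-a_1)^{s-1}\,
\frac{(n-2\rho a_1)\chi_0-12\Sigma}{48\rho}.
\end{equation}

4. If $\hat c=3$ and $g\ge2$, the correlators of genus $g$ are determined by those of
lower genus and by the genus $g$ invariant of $X$ with no insertions.
\end{theorem}

\pf The ambient part of the cone of $X$ is swept out by the vectors
$z\,e^{R(D,z)/z}1$ \cite{CK}. By Part 1 of the Main Theorem the cone is a product, and
we project to $\cH^0$. A correlator with exactly one primitive insertion vanishes
because the primitive cohomology has no monodromy invariants. Two primitive
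insertions contribute at least $\hat c-2>\hat c-3$ to the left side of (\ref{bound}).
This proves 1. Statement 2 is immediate from (\ref{bound}).

Now let $m\ge3$. We use the weights (\ref{wt}) with $w=1$, $\hat c=m$, as we may by
$(*)$. The Virasoro operators $L_k$, acting on ancestors, are the quantizations of
\[
\ell_{-1}=z^{-1},\qquad\ell_k=\ell_0(z\ell_0)^k,\qquad
\ell_0=z\pal_z+\rho q\pal_q+\mu+\tfrac12-\rho z^{-1}D,
\]
where $\mu=i-n/2$ on $H^{i,j}(X)$ \cite{G2}. For $\rho=1$ this differs from the usual
choice by a triangular change of generators. The additive constant in $L_0$ is fixed
by $[L_1,L_{-1}]=2L_0$. The $\ell_k$ preserve (\ref{dec}), so in the frame $V$ each
$L_k$ is a sum of operators of the same kind for the summands. The equation $L_0Z=0$
holds for every smooth projective variety \cite{Ge}. It also holds for the
Witten--Kontsevich factors, on which $\ell_0=z\pal_z+\frac12-\rho x_i/z$. Hence it
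holds for the residual factor.

By Lemma \ref{lattice} the frame $V^0$ is spanned by the $b_j,\gamma$ up to terms of
higher weight. Up to such terms,
\begin{equation}\label{l0}
\ell_0(z^lb_j)=\big(l+\mu_j+\tfrac12\big)z^lb_j-\rho z^{l-1}b_{j+1},\qquad b_{m+1}=0 .
\end{equation}
The constant in $L_0$ is a supertrace, to which terms raising the weight do not
contribute. So it has the usual value $\chi_0/16-\Sigma/4$. The second order part of
$L_0$ comes only from terms raising the weight, so it is a bivector of weight
greater than $m-1$. By (\ref{bound}), on the line $zv+tb_1$ it contributes nothing in
genus one, and nothing in any genus if $m=3$.

Let $G_g(t)$ be the genus $g$ residual potential on this line. By (\ref{l0}) and the
dilaton equation, the constraint $L_0$ becomes
\begin{align}
\rho\big(1-(a_2-a_1)t\big)G_1'&=-\big(\mu_0+\tfrac32\big)\frac{\chi_0}{24}+\frac{\chi_0}{16}-\frac\Sigma4,\label{ode1}\\
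\rho\big(1-(a_2-a_1)t\big)G_g'&=\big(\mu_0+\tfrac32\big)(2-2g)\,G_g\qquad(g\ge2,\ m=3).\label{odeg}
\end{align}
Equation (\ref{ode1}) gives (\ref{g1}).

For $\hat c=3$, statement 2 and (\ref{odeg}) show that genus $g$ is determined by
$\la zv\ra_g$. This number enters the graph sum for the invariant $\la z1\ra_g$ of $X$
with coefficient one, and all other terms are known or of lower genus. This proves
4.\epf

For a hypersurface with $m\ge3$, statements 2 and 3 together force
$12\Sigma=\hat c\chi_0$, which provides a check. For the quintic fourfold we have
$\rho=1$, $\hat c=18/5$, $\chi_0=824$, $h^{3,1}=120$, and the $\mu_j$ are $\pm9/5$,
$\pm3/5$. Both sides equal $14832/5$. The whole theory of this fourfold is thus built
from genus zero, the number $824$, and one Witten--Kontsevich tau function.

Corollary \ref{cor1} follows from the Main Theorem and Theorem \ref{low}.

\medskip
\noindent{\bf Proof of Corollary \ref{cor2}.} A solution of the homogeneous system is a
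function on the cone that is annihilated by the vector fields $\ell_k$, has degree
$2-2g$ under dilations, and obeys (\ref{dim}). The cone is a product, so it suffices
to construct such a function on the residual cone. We again use the weights with
$w=1$.

Consider the hypersurface $\mathcal S$ of this cone on which the coordinate along $v$
vanishes. It is transversal to $\ell_{-1}$. By (\ref{bound}) for $g=0$, its points have
weight at least $1$, and the tangent spaces $T$ of the cone at these points have
weight at least $0$. Write the part of such a point that is nonnegative in $z$ as
$x(zv+tb_1)$ plus terms of weight greater than $1$. On $\mathcal S$ put
\[
\Psi=q^{(n-3)(g-1)/\rho}\,x^{2-2g}\,G(t),
\]
where $G$ solves the differential equation in (\ref{odeg}) with $G(0)=1$. Extend
$\Psi$ by the condition $\ell_{-1}\Psi=0$.

By (\ref{l0}), $\ell_0\Psi=0$ on $\mathcal S$. For $k\ge1$ the operator $\ell_k$ raises
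the weight, so $\ell_k\Psi=0$ on $\mathcal S$ too. Since $[\ell_{-1},\ell_k]$ is a
multiple of $\ell_{k-1}$, induction on $k$ gives $\ell_k\Psi=0$ everywhere.

The differential of $\Psi$ kills $z^2T$. So $\Psi$ depends only on first jets and
satisfies the ansatz. Its Taylor coefficients are integral powers of $q$ obeying
(\ref{dim}). The string equation reduces them to coefficients in which all
insertions have degree at least $1$, so the exponents are nonnegative.\epf

\noindent{\it Remark 1.} Algorithms for the invariants of complete intersections were
known. Degeneration gives one for hypersurfaces \cite{MP} and one for all complete
intersections with primitive insertions \cite{ABPZ}. The space $M$ and the comparison
of (\ref{poly}) with (\ref{order}) come from Fan and Lee \cite{FL}. They obtain a
recursion for the ambient invariants of $X$ with $dk>2g-2$. Chen, Janda and Ruan
\cite{CJR} showed that the effective invariants, which correct quantum Lefschetz in
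higher genus, vanish under numerical conditions of the same kind as $\hat c>3$.
Genus zero and one were studied by Hu \cite{Hu} and by Guo, Zhang and Zhou
\cite{GZZ}. The use of an auxiliary polynomial theory together with its $R$-matrix
decomposition follows the work of Chang, Guo and Li \cite{CGL} on the quintic
threefold. What is new here is the inequality (\ref{bound}) for the residual factor
and the formula in all genera that it yields.

\medskip
\noindent{\it Remark 2.} For a hypersurface, $\hat c$ is the fractional Calabi--Yau
dimension of the Kuznetsov component \cite{K}. In genus zero Acosta \cite{A} related
the residual summand to the Landau--Ginzburg model of the defining polynomial. It is
natural to expect that the residual factor is a shift of the Fan--Jarvis--Ruan--Witten
partition function in all genera. We neither prove nor use this.

\appendix
\section{Appendix: The localization formula}

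We prove Lemma \ref{loc} by Givental's argument \cite{G2}, in the form used for
non-isolated fixed loci in \cite{CGT}. The divisor factors and the scalar factors
$e^{u/z}$ are accounted for by the divisor and string equations, and we omit them.

The fixed loci are described in \cite{FL}. A fixed stable map either lies in
$Y_\infty$ or corresponds to a graph. The vertices of the graph are maps to $X$ or
$Y_0$, and its edges are totally ramified covers of fibres of the exceptional
divisor. The two weights at a node between edges never cancel. So localization
assigns to each vertex an invariant of $F$ twisted by the inverse Euler class of the
normal bundle, and to each edge a bivector depending only on that edge.

The vertices that survive stabilization of the curve form a stable graph. The rest
consists of genus zero trees of three kinds: unmarked trees, trees carrying one
marked point, and trees joining two surviving flags. Summing each kind gives
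insertions $t(\psi)$, $\Lambda(\psi)\al$ and $W(\psi,\psi')$. These do not depend on the
stable graph, and $t$, $\Lambda-1$, $W$ are divisible by $y$.

Let $S$ be the twisted $S$-matrix of the fixed locus at the point of its cone with
coordinate $t$. The comparison of descendents with ancestors \cite{G2,CG} turns each
vertex into a correlator of the twisted theory at this point. It replaces $\Lambda$
and $W$ by
\[
N=[S\Lambda]_+,\qquad \widetilde W=[(S\otimes S)W]_+ .
\]

To identify these series, apply the same localization to the genus zero one-point
and two-point descendent series of $M$. The one-point series shows that the point
with coordinate $t$ is the restriction of $z\iota_M(1)$. For the two-point series,
both on $M$ and on the fixed locus, we have the identity
\[
\frac{(\al,\beta)}{x+x'}+\Big\la\!\Big\la\frac\al{x-\psi},\frac\beta{x'-\psi}\Big\ra\!\Big\ra_0
=\frac{(S(x)\al,S(x')\beta)}{x+x'} .
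\]
The two marked points either lie on one vertex or are joined by a chain. Hence
\begin{gather*}
S_M(x)=N(-x)^*S(x),\\
\frac{(S_M(x)\al,S_M(x')\beta)-(S(x)\al,S(x')\beta)}{x+x'}
=\big(\widetilde W(-x,-x'),\,S(x)\al\otimes S(x')\beta\big).
\end{gather*}
The first equation and unitarity of $S$ and $S_M$ show that $N$ is an isometry, and
that it is the map $\iota_M$ written in the ancestor frame at $t$. The second then gives
\[
\widetilde W(\psi,\psi')=\frac{1-N(\psi)N(\psi')^*}{\psi+\psi'} .
\]
With $z=-\psi$ this is the edge term of (\ref{graph}). So $\iota_M$ identifies the
theory of $M$ with the sum of the twisted theories at the points $z\iota_M(1)|_F$.

By the quantum Riemann--Roch theorem \cite{CG}, the twisted descendent potential of
$F$ is obtained from the untwisted one by rescaling by $\omega_F$ and applying the
quantization of $\Delta_F$. By the Kontsevich--Manin formula, the untwisted descendent
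potential is the quantization of $\iota_F$ applied to the ancestor potential. The
twisted theory at $z\iota_M(1)|_F$ is therefore the theory of $F$, transported to
$U_F(1)$ and rescaled by $\omega_F$. This proves Lemma \ref{loc}.

\end{document}
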